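\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\oY}{\overline{Y}}
\newcommand{\oJ}{\overline{J}}
\newcommand{\alg}{\mathrm{alg}}
\newcommand{\sm}{\mathrm{sm}}
\DeclareMathOperator{\Hom}{Hom}
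\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\id}{id}

\title{Quasi-BPS categories for K3 surfaces and hyperk\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider the reduced quasi-BPS category of a K3 surface, for a Mukai vector of positive square and any weight coprime to it. When the Picard rank is at most $19$, we prove that it is equivalent to the twisted derived category of a projective hyperk\"ahler manifold of $K3^{[n]}$-type. In every Picard rank, we prove that its Serre functor is globally a shift and that it is indecomposable.
\end{abstract}

\maketitle

\section{Introduction}

Fix a complex projective K3 surface $S$, a Mukai vector $v=dv_0$ with $v_0$ primitive and $v_0^2=2g-2\geq 2$, and an integer $w$ coprime to $d$. Put $n=v^2/2+1$. Let $\cM$ be the stack of semistable objects of class $v$ for a generic stability condition, and let $M$ be its good moduli space. This paper is about the reduced quasi-BPS category
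\[
\T=\T_S(v)^{\mathrm{red}}_w\subset D^b(\cM)_w
\]
of P\u{a}durariu--Toda \cite{PT}. For $d\geq 2$, the variety $M$ is singular, and it has no symplectic resolution unless $d=g=2$ \cite{KLS}. The category $\T$ serves as a substitute. By \cite[Theorem 1.2]{PT}, it is smooth, proper, and independent of the stability condition, and its Serre functor is $[2n]$ \'etale locally on $M$. P\u{a}durariu and Toda view it as a noncommutative hyperk\"ahler variety, and conjecture that it deforms to $D^b(S^{[n]})$ \cite[Conjecture 1.4]{PT}.

\subsection{Quasi-BPS categories as twisted derived categories}
Our main result says that, outside a countable set of surfaces, $\T$ itself comes from a hyperk\"ahler manifold.

\begin{thm}[Theorem \ref{thm:main}]\label{intro:main}
Suppose that $S$ has Picard rank at most $19$. For every $v$ and $w$ as above, there are a projective hyperk\"ahler manifold $X$ of $K3^{[n]}$-type, a class $\alpha\in\mathrm{Br}(X)$, and an equivalence
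\[
D^b(X,\alpha)\xrightarrow{\ \sim\ }\T_S(v)^{\mathrm{red}}_w .
\]
For $d\geq2$, its kernel is a maximal Cohen--Macaulay twisted sheaf on $X\times\cM$.
\end{thm}

In particular, the conjecture above holds for these surfaces, see Corollary \ref{cor:def}. We do not prove Theorem \ref{intro:main} in Picard rank $20$. Our argument uses the closure of the monodromy orbit of the period of $S$, and in that rank the orbit is closed. We also do not treat isotropic Mukai vectors.

\subsection{The Serre functor}
The next result has no restriction on $S$. It removes the words ``\'etale locally'' from \cite[Theorem 1.2 (ii)]{PT}, as expected there, and it is used in the proof of Theorem \ref{intro:main}.

\begin{thm}[Theorem \ref{thm:CY}]\label{intro:CY}
The Serre functor of $\T$ is isomorphic to $[2n]$ as a dg-functor, and $\T$ has no non-trivial semiorthogonal decomposition.
\end{thm}

\subsection{Relation to earlier work}
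For $d=1$, the category $\T$ is a twisted derived category of $M$, and both theorems are standard. Equivalences between smooth manifolds of $K3^{[n]}$-type have been obtained by deforming a vector bundle constructed by Markman \cite{Ma2}, see \cite{KK,MSYZ,Zh}, and from twisted forms of Arinkin's autoduality \cite{Ar}, see \cite{HaSh}.

For $d\geq2$, the closest statement we know is Toda's Dolbeault geometric Langlands-type conjecture for surfaces \cite{To}. It predicts equivalences of quasi-BPS categories of one-dimensional sheaves which exchange the Euler characteristic and the weight. Over the locus of integral curves it follows from \cite{Ar}. We do not prove that conjecture. Theorem \ref{intro:main} applies to Mukai vectors of any rank, whether or not $M$ has a Lagrangian fibration.

\subsection{Outline of the proof}
A spherical object gives a diagram $\cM\leftarrow P\hookrightarrow Y$, where $P\to\cM$ is a smooth cover and $Y$ is a smooth moduli space on $S$. The induced functor $\T\to D^b(Y)$ behaves like the $\PP$-functor of a Mukai flop \cite{ADM}. This gives Theorem \ref{intro:CY} (Section \ref{sec:framing}).

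We then look for the kernel as a sheaf on $X\times Y$. For a Cohen--Macaulay sheaf, the weight conditions defining $\T$ need only be checked on the largest singular strata (Section \ref{sec:CM}). The tool here is the intersection theorem, as in \cite{BKR,BrM}. We build a first kernel on a Hilbert scheme birational to $Y$, using the constructions of Arinkin and Markman (Section \ref{sec:Hilb}). Finally, we deform it and move it to other surfaces by Verbitsky's theorem on monodromy orbits \cite{Ve} (Sections \ref{sec:def} and \ref{sec:proof}). The use of that theorem for birational contractions goes back to \cite{BL,AV}.

\section{Preliminaries}

In this section, we fix notation and state the results we quote. From now on $d\geq2$. We write $\Lambda=\Lambda(S)$ for the Mukai lattice $H^*(S,\Z)$ and $\Lambda_\alg$ for its algebraic part.

\subsection{Moduli stacks and quasi-BPS categories}\label{ss:moduli}
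For $k\leq d$, let $\cM_k\to M_k$ be the stack of semistable objects of class $kv_0$ and its good moduli space. Put $n_k=(g-1)k^2+1$. \'Etale locally near a polystable object $F$, the stack has the form
\[
j\colon\mu^{-1}(0)/G\hookrightarrow R/G,\qquad R=\Ext^1(F,F),\quad G=\mathrm{Aut}(F),
\]
where $\mu$ is the moment map \cite[Theorem 5.11]{Da}. It is an irreducible normal local complete intersection of dimension $2n_k-1$, regular in codimension two \cite{KLS}. Its embedding codimension at an object $F$ is $\dim\End(F)-1$. If the distinct stable factors of a point of $M_k$ have classes $r_tv_0$, then the fiber of $\cM_k\to M_k$ over it satisfies \cite[Theorem 6.3]{CB}
\begin{equation}\label{eq:CB}
\dim(\text{fiber})\leq n_k-1-\textstyle\sum_t n_{r_t}.
\end{equation}
Let $M^{(k)}\subset M$ be the locus of sums of $k$ pairwise non-isomorphic stable objects.

Let $F=F_1\oplus F_2$ be polystable of class $v$, with $F_i$ of class $d_iv_0\neq0$, and let $\lambda$ be the cocharacter scaling $F_1$. An object $\cE\in D^b(\cM)_w$ lies in $\T$ if and only if, for all such decompositions,
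\begin{equation}\label{eq:window}
\mathrm{wt}_\lambda\big((j_*\cE)|_{R^\lambda}\big)\subset \frac{wd_1}{d}+\Big[-\frac{\eta}{2},\frac{\eta}{2}\Big],\qquad \eta=\dim R^{\lambda>0}.
\end{equation}
Indeed, these cocharacters give the facets of the zonotope in \cite[Remark 5.7]{PT}. Since $\eta$ is even, the endpoints in \eqref{eq:window} are not integers.

For the universal object $\mathcal F$, we put $\theta(y)=c_1\RHom(y,\mathcal F)\in H^2(\cM)$ for $y\in\Lambda=K^{\mathrm{top}}(S)$. For a smooth moduli space of primitive class $u$, the same formula identifies $H^2$ with $u^\perp$.

\subsection{Twisted sheaves and complex geometry}
For $\tau\in H^2(Z,\cO_Z)$, a \emph{$\tau$-twisted sheaf} is a sheaf twisted by $\exp(2\pi i\tau)$. It has integral Chern classes, which are constant in families \cite{HS}. A $\tau$-twisted bundle of rank $r$ has $c_1^{0,2}=r\tau$. Every integral class $\xi$ is the first Chern class of a $\xi^{0,2}$-twisted line bundle. On a manifold of $K3^{[n]}$-type, every Brauer class has the form $\exp(2\pi i\tau)$.

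We use Kuranishi's theorem for coherent sheaves \cite{ST,Bi} in the following form. Let $(Z_t,\tau_t)$ be a holomorphic family of twisted compact manifolds over a smooth germ, and let $K$ be a simple twisted sheaf on $Z_0$ with $\Ext^1(K,K)=0$. Then $K$ extends flatly over a subgerm defined by at most $\dim\Ext^2(K,K)$ equations. The twist only multiplies the cocycle condition on the gluing maps by given units, which does not affect the construction.

The intersection theorem says that, on a smooth variety, each component of the support of a perfect complex of length $c$ has codimension at most $c$. If all of them have codimension $c$, the complex is a shifted Cohen--Macaulay sheaf. See \cite[Section 5]{BrM}.

\begin{lemma}\label{lem:limit}
In a proper family of complex spaces, let $D_i$ be an irreducible closed analytic subset of dimension $k$ in the fiber over $t_i$, where $t_i\to0$. Then the accumulation points of $(D_i)$ do not all lie in an analytic set $\Sigma$ of dimension less than $k$.
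\end{lemma}
\begin{proof}
Suppose they do. Embed a neighborhood of an accumulation point in a polydisc $\Delta^{k-1}\times\Delta'$, such that $\overline\Delta{}^{k-1}\times\partial\Delta'$ misses $\Sigma$. This boundary also misses $D_i$ for large $i$. Then the part of $D_i$ in the polydisc is proper, hence finite, over $\Delta^{k-1}$. This is impossible.
\end{proof}

\subsection{Periods}
The \emph{period plane} of $S$ is the oriented positive plane spanned by the real and imaginary parts of the symplectic form. It is rational exactly when the Picard rank is $20$.

\begin{thm}[{\cite[Theorem 2.5, Proposition 2.7]{Ve}}]\label{thm:Ve}
Let $\Gamma$ have finite index in the special orthogonal group of a lattice of signature $(3,19)$, and let $\Omega$ be an oriented positive plane which is not rational. The closure of $\Gamma\Omega$ contains the set of oriented positive planes that contain all rational vectors of $\Omega$. No open piece of this set lies in a proper complex analytic subset of the period domain.
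\end{thm}

We also use the global Torelli theorem \cite[Theorems 1.3, 9.8]{Ma1}, \cite{BM2}. An orientation preserving isometry of Mukai lattices which matches two primitive Mukai vectors induces a parallel transport operator between the moduli spaces. A parallel transport Hodge isometry which matches two ample classes comes from an isomorphism.

\section{Framings and the Serre functor}\label{sec:framing}

In this section, we map $\T$ to the derived category of a smooth moduli space and prove Theorem \ref{intro:CY}.

\subsection{Framings}
Call $s\in\Lambda_\alg$ \emph{admissible} if $s^2=-2$, the sublattice $\cH=\Z v_0+\Z s$ is primitive, and $f=\langle v_0,s\rangle>2n$. We then put
\[
u=v+s,\qquad m=df-1,\qquad N=n+m=u^2/2+1 .
\]
Let $\Lambda_0\subset\Lambda_\alg$ be the saturation of the span of $H^0$, $H^4$, $c_1(v)$, and a primitive ample class $H$.

\begin{lemma}\label{lem:lattice}
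(i) There are isotropic $z\in\Lambda_0$ such that $\Z v_0+\Z z$ is primitive and $\langle v_0,z\rangle$ is arbitrarily large.

(ii) Every isotropic ray in $\Lambda_0\otimes\R$ which pairs positively with $v$ is a limit of rays of admissible classes in $\Lambda_0$.
\end{lemma}
\begin{proof}
For $\epsilon\in\{0,1\}$, let $y_j=(1,0,\epsilon)\exp(jH)$. Suppose that $v_0\equiv cy_j$ modulo a prime. Then $c\equiv\mathrm{rk}\,v_0\not\equiv0$, the prime divides $v_0^2+2\epsilon(\mathrm{rk}\,v_0)^2$, and the residue of $j$ is determined. So $\Z v_0+\Z y_j$ is primitive for infinitely many $j$. The polynomial $\langle v_0,y_j\rangle$ is not constant, because $v_0^2>0$. The case $\epsilon=0$ gives (i). The case $\epsilon=1$ gives a class $s$ with $s^2=-2$ and $\Z v_0+\Z s$ primitive.

For (ii), it suffices by density to treat the ray of an integral isotropic $z$ with $\langle s,z\rangle\neq0$. Choose $a\in z^\perp\cap\Lambda_0$ with $a^2\neq0$, and put
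\[
s_j=s+j\langle s,z\rangle a-\big(j\langle s,a\rangle+j^2\langle s,z\rangle a^2/2\big)z .
\]
Then $s_j^2=-2$, and the rays of $\pm s_j$ tend to that of $z$. A prime modulo which $v_0$ is a multiple of $s_j$ divides $\langle s,z\rangle^2v_0^2+2\langle v_0,z\rangle^2$. If $j$ is a multiple of this number, then $s_j\equiv s$ modulo that prime. So there is no such prime.
\end{proof}

Let $s$ be admissible, and let $h\in(\cH^\perp\cap\Lambda_\alg)\otimes\R$ be very general with $h^2>0$. No class of square $-2$ is orthogonal to both $h$ and $v$. By \cite{Br}, for one choice of the sign of $h$ there is a stability condition $\sigma_0$ with central charge $\langle h+\sqrt{-1}\,v,-\rangle$. We call $(s,\sigma_0)$ a \emph{framing}.

A stable object of phase $1/2$ has class $kv_0+ls$, where
\[
(2g-2)k+fl>0,\qquad (2g-2)k^2+2fkl-2l^2\geq-2 .
\]
These inequalities force $k\geq0$. They force $l=1$ if $k=0$, and $l\geq0$ if $1\leq k\leq d$. Hence there is a stable spherical object $A$ of class $s$, and the stable factors of semistable objects of class $v$ have classes in $\Z v_0$. We may therefore define $\cM$ and $\T$ using $\sigma_0$.

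Let $\cY$ be the rigidified stack of $\sigma_0$-semistable objects of class $u$, with good moduli space $\oY$. Let $Y\subset\cY$ consist of the objects with no non-zero subobject of class in $\Z v_0$. This is the moduli space for a chamber adjacent to $\sigma_0$. By \cite{BM1,BM2}, it is a projective hyperk\"ahler manifold of dimension $2N$, and
\[
\pi\colon Y\to\oY
\]
is the birational contraction defined by the nef class $\pm h$. The contracted curves are those orthogonal to $\cH^\perp$. The singular locus of $\oY$ has dimension at most $2n+2(d-1)f\leq 2N-4$. Since symplectic resolutions are semismall, $\pi$ contracts no divisor. We embed $M$ in $\oY$ by $F\mapsto A\oplus F$.

The bundle $\mathcal V=\mathcal{E}xt^1(\mathcal F,A)$ on $\cM$ has rank $m+1$ and weight $-1$. The complement $\widetilde P$ of its zero section parametrizes non-split extensions $0\to A\to I\to F\to0$. We get maps
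\[
\cM\xleftarrow{\ q\ }\widetilde P\xrightarrow{\ i\ }\cY,\qquad\text{and we put}\quad P=\widetilde P\cap Y=\pi^{-1}(M).
\]
Near a polystable object $A\oplus F$, with $V=\Ext^1(F,A)$, the local model is
\begin{equation}\label{eq:chart}
\cY=\{(\zeta,a,a^*)\in R\oplus V\oplus V^\vee:\mu(\zeta)+a^*a=0\}/G,\qquad \widetilde P=\{a\neq0,\ a^*=0\}.
\end{equation}
Here $Y$ is the locus where $a$ kills no non-zero subrepresentation of $\zeta$. Thus $\widetilde P\setminus P$ has codimension at least $f-d\geq2$ in each fiber of $q$. The trace of the equation in \eqref{eq:chart} is $\langle a,a^*\rangle=0$. So $\widetilde P$ is regularly embedded in $\{a\neq0\}$ with codimension $m$, and its normal bundle is
\[
\mathcal N=\ker(q^*\mathcal V^\vee\to\cO).
\]
This is the relative cotangent bundle of $\widetilde P$, viewed as a $\PP^m$-fibration over the rigidification of $\cM$. In particular,
\begin{equation}\label{eq:canon}
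c_1(\omega_P)=-q^*\theta(s).
\end{equation}

A \emph{line} will mean a line in $\PP\Ext^1(F,A)$, for a simple object $F$, which is contained in $P$. Let $P^{(k)}\subset P$ be the locus where $F$ is a sum of $k$ non-isomorphic stable objects. The fibers of $P^{(k)}\to M^{(k)}$ are products of $k$ projective spaces.

\begin{lemma}\label{lem:intrinsic}
The sets $M$ and $P$, the sets $M^{(k)}$ and $P^{(k)}$ for $k\leq3$, and the lines are determined by the map $\pi$, analytically locally on $\oY$.
\end{lemma}
\begin{proof}
Near a point outside $M$, the space $\oY$ has a smooth factor of dimension at least $2f>2n$. This factor comes from the stable summand of class $kv_0+s$ with $k\geq1$. Near $M^{(1)}$, the singular locus of $\oY$ is $M^{(1)}$. So $M$ is the closure of the set where the singular locus has local dimension $2n$. This determines $P$.

For $k\leq3$, a point lies in $M^{(k)}$ exactly when the largest embedding codimension of $P$ along its fiber is $k-1$. The set $P^{(k)}$ is where this value is attained. Finally, the fibers of $q$ over simple objects are the leaves of the foliation of the smooth locus $P^\sm$ which extends $P^{(1)}\to M^{(1)}$. Lines are recognized inside them by their degree against $\omega_P$.
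\end{proof}

\subsection{The framing functor}
Let $\Psi=i_*q^*\colon\T\to D^b(Y)$. It has a right adjoint $\Psi^R$, because both categories are smooth and proper.

\begin{prop}\label{prop:P}
The dg-functor $\Psi^R\Psi$ has an increasing filtration, starting with the unit, whose graded pieces are $\id,\id[-2],\ldots,\id[-2m]$.
\end{prop}
\begin{proof}
First work on the open substack $\{a\neq0\}$ of $\cY$. The functor $i^!i_*$ has a canonical filtration with graded pieces $(-)\otimes\wedge^k\mathcal N[-k]$. The weight zero part of $q_*\wedge^k\mathcal N$ is $\cO[-k]$. So $\RHom(i_*q^*\cE,i_*q^*\cE')$ has a functorial filtration with graded pieces $\RHom(\cE,\cE')[-2k]$. It remains to show that, for $\cE,\cE'\in\T$, this complex does not change on restriction to $Y$.

We check this in the chart \eqref{eq:chart}. Koszul duality \cite[Theorem 2.1, Lemma 2.2]{PT} turns $i_*q^*\cE$ into a graded matrix factorization of $\mathrm{tr}\,\xi(\mu(\zeta)+a^*a)$ on $(R\oplus V\oplus V^\vee\oplus\mathfrak g)/G$. Its factors come from representations $\Gamma\otimes\wedge^kV$, where the weights of $\Gamma$ satisfy \eqref{eq:window}.

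The Kempf--Ness strata are indexed by the dimension vector of the largest subspace which is invariant under $\zeta$ and $\xi$ and is killed by $a$. The cocharacter $\lambda$ of a stratum scales this subspace. Let the subspace have class $d_1v_0$. On $\{a\neq0\}$ we have $0<d_1<d$. The width of the stratum is $\eta+d_1f$. The weights of $\Gamma\otimes\wedge^kV$ lie in an interval of this length, whose endpoints are not integers. So any two weights differ by less than the width. By the quantization theorem \cite{HL}, morphisms do not change on restriction from $\{a\neq0\}$ to the stable locus.

At a critical point, $\xi$ commutes with $\zeta$ and $a\xi=0$. At a stable critical point this forces $\xi=0$, so the point lies over $Y$. Hence Koszul duality identifies matrix factorizations on the stable locus with complexes on $Y$.
\end{proof}

\subsection{The Serre functor}

\begin{thm}\label{thm:CY}
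We have $S_\T\cong[2n]$, and $\T$ has no non-trivial semiorthogonal decomposition.
\end{thm}
\begin{proof}
Let $\mathbb B$ be an orthogonal summand of $\T$. Let $Z\subset P$ be the support of $\Psi(\mathbb B)$, and let $c\geq m$ be its codimension in $Y$. We claim that
\begin{equation}\label{eq:HH}
HH_j(\mathbb B)=0\quad\text{for }|j|>2N-2c .
\end{equation}
Restrict $\Psi$ to $\mathbb B$. The kernel of $\Pi=\Psi\Psi^R$ is supported on $Z\times Z$. It acts on $HH_*(Y)=H^*(Y,\C)$ through an algebraic cycle on $Z\times Z$. So the image of $\Pi$ lies in the sum of the $H^{p,q}$ with $\min(p,q)\geq c$, and $\Pi$ kills the $H^{p,q}$ with $\max(p,q)>2N-c$. Thus $\Pi^2=0$ in the degrees of \eqref{eq:HH}. On the other hand, $\Psi^R\Pi^2\Psi$ acts on $HH_*(\mathbb B)$ by $(m+1)^3$, by Proposition \ref{prop:P}. This proves the claim.

Put $\mathsf S=S_\T[-2n]$ and $\mathsf R=\Psi^R\Psi$. Dualize the filtration of Proposition \ref{prop:P}, using Serre duality on $Y$. This gives a second filtration of $\mathsf R$, with graded pieces $\mathsf S,\mathsf S[-2],\ldots,\mathsf S[-2m]$. For an endofunctor $\mathsf F$, consider the maps of bounded complexes
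\[
\RHom(\mathsf F,\id)\to\RHom(\mathsf F,\mathsf R)\leftarrow\RHom(\mathsf F,\mathsf S).
\]
By the two filtrations, the three complexes have their lowest cohomology in the same degree, and both maps are isomorphisms up to that degree.

For $\mathsf F=\id$, the third complex is a shift of Hochschild homology. It has no negative cohomology, by \eqref{eq:HH} for $\mathbb B=\T$. Hence $HH^{<0}(\T)=0$. So the third complex has no negative cohomology for $\mathsf F=\mathsf S$ either. In both cases the maps are bijective in degree zero. Therefore $\id\to\mathsf R$ and $\mathsf S\to\mathsf R$ factor uniquely through each other, and $\mathsf S\cong\id$.

It follows that every semiorthogonal decomposition of $\T$ is orthogonal. A non-zero summand $\mathbb B$ has $HH_{2n}(\mathbb B)\neq0$, because $HH^0(\mathbb B)\neq 0$. By \eqref{eq:HH} we get $Z=P$, so a generator of $\mathbb B$ has full support on $\cM$. The weight $w$ skyscraper sheaf at a stable point is an indecomposable object of $\T$. It is not orthogonal to this generator, so it lies in $\mathbb B$. Hence there is only one non-zero summand.
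\end{proof}

\section{Cohen--Macaulay kernels}\label{sec:CM}

In this section, we give a criterion for a sheaf on $X\times Y$ to come from an equivalence with $\T$.

\subsection{Purity of the weight conditions}
Let $X$ be a smooth connected variety, and let $W$ be a maximal Cohen--Macaulay sheaf of weight $w$ on $X\times\cM$, possibly twisted along $X$. We call $W$ \emph{narrow} if the following hold.
\begin{itemize}
\item It is locally free over $X\times M^{(2)}$ outside codimension two, and over a dense open subset of $X\times M^{(3)}$.
\item At a general point $(x,F_1\oplus F_2)$, its $\lambda$-weights $w_1$ satisfy
\begin{equation}\label{eq:narrow}
|w_1-wd_1/d|\leq(g-1)d_1d_2 .
\end{equation}
\end{itemize}

\begin{prop}\label{prop:purity}
A narrow sheaf satisfies \eqref{eq:window} everywhere.
\end{prop}
\begin{proof}
Fix a chart and $\lambda$. The fixed locus $\mu^{-1}(0)^\lambda$ is smooth over $\cM_{d_1}\times\cM_{d_2}$. Suppose that \eqref{eq:window} fails, and let $Z\subset X\times\mu^{-1}(0)^\lambda$ be a component of the locus where it fails. Let $(x,E_1\oplus E_2)$ be a general point of $Z$. Put
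\[
e=\dim\End(E_1\oplus E_2),\qquad \kappa=\dim\Hom(E_1,E_2)+\dim\Hom(E_2,E_1).
\]

Near this point, $\mu^{-1}(0)$ has codimension $e-1$ in a smooth $\lambda$-invariant subvariety $R'\subset R$. Its fixed locus has codimension $e-\kappa-2$ in $R'^\lambda$. The derived fibers of the pushforwards of $W$ to $R$ and to $R'$ differ by a fixed exterior algebra. So the failure locus is the support of a sum of weight spaces of the restriction to $X\times R'^\lambda$ of the pushforward to $X\times R'$. This is a perfect complex of length at most $e-1$, because $W$ is maximal Cohen--Macaulay. The intersection theorem gives
\begin{equation}\label{eq:upper}
\mathrm{codim}\big(Z,X\times\mu^{-1}(0)^\lambda\big)\leq\kappa+1 .
\end{equation}

Let $a_{it}$ be the multiplicity in $E_i$ of a stable object of class $r_tv_0$. Put
\[
c_i=n_{d_i}-\sum_{a_{it}>0}n_{r_t}.
\]
Expanding $d_i^2=(\sum_t a_{it}r_t)^2$ gives $c_i\geq\sum_{a_{it}>0}(a_{it}^2-1)$. By \eqref{eq:CB}, the codimension of $Z$ is at least $c_1+c_2+2\sum' n_{r_t}$, where $\sum'$ runs over the common factors of $E_1$ and $E_2$. If there is a common factor, this is at least
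\[
\textstyle\sum'(a_{1t}^2+a_{2t}^2+2)\geq2\sum'a_{1t}a_{2t}+2\geq\kappa+2,
\]
which contradicts \eqref{eq:upper}.

So $\kappa=0$ and $c_1+c_2\leq1$. We have $c_i=0$ only if $E_i$ is stable, and $c_i=1$ only if $E_i$ has exactly two non-isomorphic factors. Thus $Z$ lies over a subset of codimension at most one in $X\times M^{(2)}$, or it dominates a component of $X\times M^{(3)}$. In both cases $W$ is locally free at our point. Its weights there satisfy \eqref{eq:narrow}, because $X\times\cM_{d_1}\times\cM_{d_2}$ is irreducible. The Koszul complex of $\mu$ changes weights by at most $\dim\mathfrak g^{\lambda>0}$, and
\[
\eta/2=(g-1)d_1d_2+\dim\mathfrak g^{\lambda>0}.
\]
So \eqref{eq:window} holds at our point, a contradiction.
\end{proof}

\subsection{Seeds}
Fix a framing. A \emph{model} is a moduli space $Y'$ of class $u$ for a generic stability condition, with a path from this stability condition to the chamber of $Y$. Let $Y^\circ\subset Y\cap Y'$ be the open set of objects which are stable along the path, and put $P^\circ=P\cap Y^\circ$. For a kernel $K$, let $\Phi_K$ be its integral transform, and let $\mathcal R_K$ be the kernel of $\Phi_K^R\Phi_K$.

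\begin{defn}
A \emph{seed of slope} $\bb\in\Lambda_\Q$ consists of a model $Y'$, a projective manifold $X$ of $K3^{[n]}$-type, and a twisted sheaf $K$ on $X\times Y'$, with the following properties.
\begin{itemize}
\item[(a)] $K$ is Cohen--Macaulay, and its support is the closure of $X\times P^\circ$. On $X\times Y^\circ$ it is an $\cO_{X\times P^\circ}$-module, of some rank $r>0$.
\item[(b)] The cohomology sheaves of $\mathcal R_K$ are $\cO_\Delta$ in degrees $0,2,\ldots,2m$, and zero otherwise.
\item[(c)] A general fiber $\PP^m$ of $X\times P\to X\times M$ lies in $X\times P^\circ$, and $K$ restricts to $\cO(-w)^{\oplus r}$ on it. The lines in $X\times P^\circ$ on which $K$ restricts to $\cO(-w)^{\oplus r}$ cover $X\times P$ outside codimension two.
\item[(d)] Consider the points of $X\times(P^{(k)}\cap P^\circ)$ at which $K$ is locally free over $X\times P$. Their image in $X\times M^{(k)}$ is dense for $k=3$, and has complement of codimension at least two for $k=2$.
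\item[(e)] Over each component of $X\times M^{(2)}$, some fiber of $X\times P^{(2)}$ consists of such points, and $K$ restricts on it to a sum of line bundles $\cO(-w_1,w_1-w)$ satisfying \eqref{eq:narrow}.
\item[(f)] For $x\in X$, we have $c_1(K_x)/r=q^*\theta(\bb)$ in $H^2(P^\sm\cap P^\circ,\Q)=H^2(P^\sm,\Q)$.
\end{itemize}
The seed is \emph{strict} if the path is constant and $K$ is untwisted along $Y$.
\end{defn}

\begin{prop}\label{prop:seed}
A strict seed has the form $K=i_*q^*W$ for a narrow sheaf $W$, and $\Phi_W\colon D^b(X,\alpha)\to\T$ is an equivalence. Moreover, for any framing with the same stack $\cM$, the sheaf $i_*q^*W$ is a strict seed of the same slope.
\end{prop}
\begin{proof}
The sheaf $K$ is maximal Cohen--Macaulay on $X\times P$, hence reflexive. Let $W$ be the weight $w$ part of $q_*K$. It is coherent and reflexive. By (c), the map $q^*W\to K$ is an isomorphism over the generic point of $X\times\cM$.

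Consider a general point of a prime divisor of $X\times\cM$. A local basis of $W$ restricts to linearly independent sections of $K(w)$ on the fiber over this point. By (c), the fiber contains a line on which $K(w)$ is trivial. A section which vanishes at a point of this line vanishes on all nearby lines through that point, so it is zero. Hence the basis generates $K(w)$ along the line. So $q^*W\to K$ is an isomorphism in codimension one, and therefore everywhere.

Since $P\to\cM$ is smooth and surjective, $W$ is maximal Cohen--Macaulay. It is narrow by (d) and (e). By Proposition \ref{prop:purity}, the functor $\Phi_W$ takes values in $\T$, and $\Phi_K=\Psi\Phi_W$.

By Proposition \ref{prop:P}, $\mathcal R_K$ is filtered by the complexes $\mathcal R_W[-2k]$ for $0\leq k\leq m$. So $\mathcal R_K$ and $\mathcal R_W$ have the same lowest cohomology sheaf, and their top degrees differ by $2m$. By (b), the unit $\cO_\Delta\to\mathcal R_W$ is an isomorphism. Thus $\Phi_W$ is fully faithful, and it is an equivalence by Theorem \ref{thm:CY}.

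For another framing, (b) follows from Proposition \ref{prop:P}. The other conditions follow directly from the properties of $W$.
\end{proof}

\section{A seed on the Hilbert scheme}\label{sec:Hilb}

In this section, we construct a seed on a K3 surface $S$ with $\mathrm{Pic}(S)=\Z H$ and $H^2=2g-2$. Let $f$ be large in terms of $d$ and $g$. Put $\beta=dH$, $N=n+df-1$, and
\begin{equation}\label{eq:vectors}
v=(0,\beta,1-N-n),\qquad s=(1,-\beta,n),\qquad u=(1,0,1-N).
\end{equation}
Note that $d$ divides $N$, and that $s$ is admissible with $\langle v_0,s\rangle=f$.

\begin{prop}\label{prop:Hilb}
Let $\bar z\in H^2(S,\Z)$ be isotropic, with $\Z H+\Z\bar z$ primitive of rank two. Let $b\in\kappa\bar z+H^2(S,\Z)$, where $\kappa\in\Q$ has denominator $r_0>dn$. Suppose that $b\cdot\beta=N-w$. Then there is a seed of slope $(-1,b,0)+v/2$ with $Y'=S^{[N]}$.
\end{prop}

\subsection{The model}\label{ss:model}
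Let $B_0\in\Q H$ satisfy $v_0=\exp(B_0)H$. Consider the geometric stability conditions with central charge $\langle\exp(B_0+\sqrt{-1}\,tH),-\rangle$. The imaginary part is $t\langle v_0,-\rangle$. The real part vanishes on $s$ at one value $t_0$, which gives a framing after rescaling. Since $t_0$ grows with $f$, the stack $\cM$ consists of Gieseker semistable sheaves. Also $A=\cO(-\beta)$, since line bundles are stable in this region. For $t\gg t_0$, the moduli space of class $u$ is $S^{[N]}$.

Along this ray the heart is constant, and each slope inequality is linear in $t^2$. So an object which is stable at both ends is stable in between. Let $\cC\to B=|\beta|$ be the universal curve. Then $P^\circ$ is the set of torsion-free extensions of $F\in\cM$ by $A$. Equivalently, it is the open set of pairs $(Z\subset C)\in\cC^{[N]}$ for which $F=I_{Z/C}$ is semistable.

An extension class is a section of $\mathcal Hom_C(F,\cO_C)$, and this sheaf is very positive for large $f$. For reduced $C$, the extension is torsion-free when the section vanishes on no component. In the fiber of $P\to\cM$ over such an $F$, the complement of $P^\circ$ therefore has codimension at least two. It is empty if $C$ is integral, or if $F$ is a sum of sheaves on distinct integral curves.

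Non-reduced curves have codimension at least three in each $|kH|$, and the support maps $M_k\to|kH|$ are equidimensional \cite{Sc}. Together with \eqref{eq:CB}, this shows that the sheaves with non-reduced support have codimension at least two in $\cM$ and in $M^{(2)}$. They are nowhere dense in $M^{(3)}$.

\subsection{A second K3 surface}
The algebraic classes for the twist $b^{0,2}$ are
\[
\exp(b)(kr_0,lH,c),\qquad k,l\in\Z,\quad c\in-l(N-w)/d+\Z .
\]
Such a class has square $(2g-2)l^2-2kr_0c$. Put $v_U=\exp(b)(r_0,0,0)$ and $v_L=\exp(b)(0,\beta,0)$.

The least positive rank is $r_0$. So torsion-free twisted sheaves of class $v_U$ are slope stable. They are locally free, as otherwise the double dual would have square at most $-2r_0$. By \cite{Yo}, they form a K3 surface $S'$, and the universal bundle $\mathcal U$ gives an equivalence between twisted derived categories of $S'$ and $S$. A class is orthogonal to $v_U$ only if $c=0$, and this forces $d\mid l$. Hence $\mathrm{Pic}(S')=\Z\beta'$, where $\beta'$ is the image of $v_L$. In particular, all curves in $B'=|\beta'|$ are integral of genus $n$.

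Let $\oJ$ be the moduli space of stable twisted sheaves of class $v_L$ on $S$. Consider the stability conditions with central charge $\langle\exp(b+\sqrt{-1}\,tH),-\rangle$, see \cite{Br,HMS}. They exist for all $t>0$, since no class with $l=0$ has square $-2$. A stable factor of a semistable object of class $v_L$ has $0<l\leq d$ and $c=kr_0t^2(g-1)$. If $k\neq0$, then $kc\geq1/d$, and the square is less than $-2$. So $k=c=0$ and $l=d$. Thus this ray meets no wall for $v_L$.

The objects $\mathcal U_y[1]$, for $y\in S'$, are stable of phase one along the ray. So these stability conditions are also geometric on $S'$, where they approach the large volume limit as $t\to0$. Hence each $L\in\oJ$ satisfies $L[-1]=\Phi_{\mathcal U}(L')$ for a stable twisted sheaf $L'$ on a curve in $B'$, and this identifies the two moduli spaces. Let $\cL$ and $\cL'$ be the universal sheaves.

The two support maps are different Lagrangian fibrations of $\oJ$, and $\oJ$ has Picard rank two. The sum of the two nef classes is therefore ample, so the map
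\begin{equation}\label{eq:finite}
\oJ\to B'\times B
\end{equation}
is finite and flat.

\subsection{The kernel}
Let $\cQ$ on $\oJ\times S^{[N]}$ be the image of $\cL^{\boxtimes N}\otimes\mathrm{sgn}$ under the McKay equivalence \cite{BKR,Ha}. Define $\cQ'$ on $\oJ\times S'^{[N]}$ in the same way. These constructions are local over the symmetric product, so they apply to twisted sheaves.

We recall the argument of \cite[Sections 3--5]{Ar}. The sheaf $L^{\boxtimes N}$ has a resolution of length $N$. Its pullback to the isospectral Hilbert scheme, which is Cohen--Macaulay, has support of codimension $N$. So $\cQ$ is a sheaf, flat over $\oJ$. Where $L$ is invertible on its support, $\cQ$ is the line bundle
\begin{equation}\label{eq:Q}
\det H^0(L\otimes\cO_Z)=\det R\Gamma(L)\otimes\det R\Gamma(L\otimes F)^{-1}
\end{equation}
on $\oJ\times_B\cC^{[N]}$. By flatness, $\cQ$ is a sheaf on this fiber product everywhere.

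Let $\cC'\to B'$ be the universal curve. Let $X$ be the moduli space of the sheaves $I_{Z/C'}$ on $S'$, with $Z$ of length $N$. It is a projective manifold of $K3^{[n]}$-type. Since $N>2n-2$, the scheme $\cC'^{[N]}$ is a $\PP^m$-fibration over $X$ and embeds in $S'^{[N]}$. Its normal bundle is the relative cotangent bundle.

Apply \cite[Theorem C and Section 4]{Ar} \'etale locally on $B'$. It shows that $\cQ'$ is a twisted line bundle on $\cC'^{[N]}$ times the pullback of a twisted sheaf $\mathcal P$ on $\oJ\times_{B'}X$, and that $\Phi_{\mathcal P}$ is an equivalence. Thus $\Phi_{\cQ'}=\Psi'\Phi_{\mathcal P}$, where $\Psi'$ pulls back to $\cC'^{[N]}$, tensors by this line bundle, and pushes forward to $S'^{[N]}$.

Let $\Xi$ be the McKay conjugate of $\mathrm{sgn}\otimes\Phi_{\mathcal U}^{\boxtimes N}$. It is an equivalence between twisted derived categories of $S'^{[N]}$ and $S^{[N]}$. The inverse McKay transform of a point is a sheaf of finite length, so the kernel of $\Xi$ is a vector bundle, as in \cite{Ma2}. Since $(L[-1])^{\boxtimes N}=L^{\boxtimes N}\otimes\mathrm{sgn}[-N]$, we have $\Xi\Phi_{\cQ'}=\Phi_{\cQ}[-N]$. Let $K$ be the kernel of
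\begin{equation}\label{eq:K}
\Xi\Psi'\cong\Phi_{\cQ}\Phi_{\mathcal P}^{-1}[-N].
\end{equation}

By the left side, $K$ is the pushforward of a vector bundle along a $\PP^m$-fibration. So it is a perfect complex of length at most $m$. By the right side, it is pushed forward from $X\times\cC^{[N]}$. The punctual Hilbert scheme of length $k$ on a surface has dimension $k-1$, so $\dim\cC^{[N]}=N+n=2N-m$. By the intersection theorem, $K$ is a Cohen--Macaulay sheaf of codimension $m$ after a shift.

The scheme $\cC^{[N]}$ is a local complete intersection, flat over $B$ with integral general fiber, so it is integral. This proves (a). Condition (b) holds for $\Psi'$ by the first paragraph of the proof of Proposition \ref{prop:P}, so it holds for $K$.

\subsection{The weights}
By \eqref{eq:finite} and \eqref{eq:K}, the sheaf $K$ near a point $(x,Z\subset C)$ is a finite sum of contributions. They come from the sheaves $L\in\oJ$ lying over $(C'_x,C)$, where $C'_x$ is the support of $x$. Suppose that $\cQ$ is flat over $\cC^{[N]}$ at all these points. Then $K$ is perfect and maximal Cohen--Macaulay on $X\times P^\circ$ there, so it is locally free. Flatness holds in the following two cases.
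\begin{itemize}
\item[(1)] Each $L$ is invertible. This holds for all $x$ if $C$ is smooth. It holds for general $x$ if $C$ is reduced, since invertible sheaves are then dense in the fiber of $\oJ$ over $C$.
\item[(2)] Each $L$ is invertible away from one point, at which $Z$ has length at most one. Then $\cQ$ is locally a line bundle or a pullback of $\cL$. The sheaf $\cL$ is flat over the smooth variety $\cC$, being maximal Cohen--Macaulay on $\oJ\times_B\cC$.
\end{itemize}
In case (1), formula \eqref{eq:Q} shows that $K$ is pulled back from a bundle on $X\times\cM$ of weight $-\chi(L\otimes F)=N-\chi(L)=w$. Case (1) holds at the general point of every divisor of $X\times\cM$. With Subsection \ref{ss:model}, this proves (c).

Case (1) also holds at general points of $X\times M^{(3)}$, and at general points of divisors of the form $X\times D\subset X\times M^{(2)}$. At a general point of any other divisor of $X\times M^{(2)}$, the curve $C=C_1\cup C_2$ is a nodal union of two smooth curves, and $C'_x$ moves in dimension at least $n-1$. The stable sheaves on $C$ which are non-invertible at two nodes form a family of dimension at most $n-2$. So case (2) holds for a general $Z$. This proves (d).

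For (e), take $C=C_1\cup C_2$ as above and $L$ invertible. Put
\[
\epsilon=\deg L|_{C_1}-(d_1/d)\deg L .
\]
At $F_1\oplus F_2$, the weight of \eqref{eq:Q} is $w_1=-\chi(L\otimes F_1)=wd_1/d-\epsilon$. Stability of $L$ says that
\[
0<\chi(L|_{C_1})-(d_1/d)\chi(L)<C_1\cdot C_2=2(g-1)d_1d_2 .
\]
The middle term equals $\epsilon+(g-1)d_1d_2$. This gives \eqref{eq:narrow}.

\subsection{The slope}
Take $x$ general. The fiber $J\subset\oJ$ over $C'_x$ is an abelian variety, and $\nu\colon J\to B$ is finite and flat of degree $r$. Normalize $\cL'$ to be numerically trivial on the slices $J\times\{\mathrm{pt}\}$. Up to a numerically trivial twist on $J$, we then have $K_x=\nu_*\cQ$.

Let $\phi$ be the hyperplane class of $B$, and put $\delta=-c_1(\cO^{[N]})$. We use the same letter for a class on $S$ and for the induced class on $S^{[N]}$. Since $H^3(S')=0$, Riemann--Roch gives $v(\cL')=v(L')-\Theta\otimes[\mathrm{pt}]$ on $J\times S'$, where $\Theta$ is the theta class. Applying $\Phi_{\mathcal U}$, we find that $v(\cL)$ is $\exp(b)$ times a class of degree two. That class is the class $\beta+\phi$ of the support.

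Compare this with Riemann--Roch for $J\times_B\cC\subset J\times S$, and push forward by $\nu$. The Gysin map on $H^2(\cC,\Q)$ is injective by the Lefschetz theorems, so
\[
\nu_*c_1(\cL)/r=b+(\beta+\phi)/2\quad\text{on }\cC .
\]
Outside codimension two, $\cQ$ is the norm of $\cL$ along $Z$, twisted by $-\delta$. Also $c_1(\nu_*\cO_J)/r=K_B/2=-(n+1)\phi/2$, since $\omega_J$ is trivial. Therefore
\[
c_1(K_x)/r=b+\beta/2-\delta+(N-n-1)\phi/2 .
\]
On $P^\circ$, the universal extension is the universal ideal sheaf twisted by $\phi$. Hence
\[
q^*\theta(1,0,0)=\delta+(1-N)\phi,\qquad q^*\theta(0,b,0)=b,\qquad q^*\theta(0,0,1)=\phi .
\]
So $c_1(K_x)/r=q^*\theta\big((-1,b,0)+v/2\big)$. This proves (f), and Proposition \ref{prop:Hilb} follows. \qed

\section{Deformations of seeds}\label{sec:def}

In this section, we move a seed from one K3 surface to another.

\begin{prop}\label{prop:move}
Suppose that a K3 surface $S_0$ has a framing with class $s$ and a seed of slope $\bb$. Let $S$ be a projective K3 surface of Picard rank at most $19$. Identify $\Lambda(S)$ with $\Lambda(S_0)$ by an orientation preserving isometry, and assume that:
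\begin{itemize}
\item the classes $v$, $s$, and $\bb$ are algebraic on $S$;
\item every rational vector in the period plane of $S$ lies in the period plane of $S_0$.
\end{itemize}
Then $S$ has a framing with class $s$ and a strict seed of slope $\bb$.
\end{prop}

\begin{proof}
Let $(Y',X,K)$ be the seed on $S_0$, and let $\ell\subset P^\circ$ be a line. Let $T\subset\Def(Y)$ be the hypersurface where the symplectic form $\omega_t$ satisfies $\int_\ell\omega_t=0$. It is a $20$-dimensional germ of the period domain of $\cH^\perp$.

By \cite[Theorem 1.1]{BL}, $\pi$ deforms over $T$ to maps $\pi_t\colon Y_t\to\oY_t$, and the family $\oY_t$ is locally trivial. The vector fields which trivialize it lift to the family $Y_t$, because $\pi$ contracts no divisor. So the family of maps $\pi_t$ is trivial locally on $\oY$. By Lemma \ref{lem:intrinsic}, the sets $P$, $P^{(k)}$, and the lines deform with it.

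\emph{Step 1: comparing $Y$ and $Y'$.}
Each wall on the path gives two symplectic resolutions $Y^\pm\to Z$, which are isomorphisms over $Y^\circ$. By \cite[Theorem 2.2]{Na}, they extend to maps of universal families over finite surjective maps $\Def(Y^\pm)\to\Def(Z)$. Taking fiber products, we get a germ $D$ which is finite and surjective over all these Kuranishi spaces.

Over $D$, the families $Y_t$ and $Y'_t$ are identified near each compact subset of $Y^\circ$. Outside an analytic subset $D_0$, this identification extends to an isomorphism $Y_t\cong Y'_t$. At each point of $D_0$, a non-zero class in the span of the curves contracted at some wall remains Hodge. The class of $\ell$ lies in none of these spans.

\emph{Step 2: deforming $K$.}
We have $\Ext^*(K,K)=\Ext^*(\cO_\Delta,\mathcal R_K)$. The groups $\Ext^k(\cO_\Delta,\cO_\Delta)$ have dimensions $1$, $0$, and at most $23$ for $k=0,1,2$. So (b) shows that $K$ is simple, $\Ext^1(K,K)=0$, and $\dim\Ext^2(K,K)\leq24$.

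Each of $X$ and $Y'$ has $21$ deformation parameters, and one more for the twist. By Kuranishi's theorem, $K$ extends over a subgerm $T'$ of this $44$-dimensional space, with $\dim T'\geq20$. The sheaves $K_t$ are Cohen--Macaulay of codimension $m$ and flat over $X_t$. They satisfy (b), because $\mathcal R_K$ has only even cohomology and $\cO_\Delta$ is rigid. By (b), $X_t$ is an open subspace of the moduli space of simple twisted sheaves on $Y'_t$, and $K_t$ is its universal family.

We claim that $T'\to\Def(Y')$ is finite. By the last remark, a point of the central fiber is determined by the twist $\tau$ on $Y'$. Let $\widetilde Z$ resolve a component of the support of some $K_{t,x}$. Then $\tau|_{\widetilde Z}$ is the $(0,2)$-part of a rational class. Since $\dim\widetilde Z>N$, the symplectic form is non-zero on $\widetilde Z$. Polarized Hodge structures are semisimple, so $\tau$ itself is the $(0,2)$-part of a rational class. Hence the central fiber is countable, which proves the claim.

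Let $T''$ be a component of $T'\times_{\Def(Y')}D$ of dimension at least $20$. Take $x$ and a fiber $\PP^m$ as in (c). Choose $2n$ local functions on $\oY$ which restrict to coordinates on $M$. They extend to the family near $\PP^m$, because $\pi$ deforms over $\Def(Y)$ \cite{Na}. They map the support of $K_{t,x}$ near $\PP^m$ properly to a polydisc. A non-empty fiber of this map is compact, of some dimension $k>0$. It is homologous to a non-zero multiple of a linear subspace of $\PP^m$, and $\omega_t^k$ vanishes on it. Thus $(\int_\ell\omega_t)^k=0$.

So $T''$ maps finitely onto $T$. It also maps onto the corresponding hypersurface in each Kuranishi space of Step 1. Hence $T''$ does not map into $D_0$.

\emph{Step 3: reaching $S$.}
Let $\Gamma\subset SO(\cH^\perp)$ be a subgroup of finite index whose elements extend, by the identity on $\cH$, to orientation preserving isometries $\gamma$ of $\Lambda$ with $\gamma\bb-\bb\in\cH^\perp$. Let $\Omega$ be the period plane of $S$. By Theorem \ref{thm:Ve}, there are points $t_i\to0$ of $T''$, not over $D_0$, with periods $\gamma_i\Omega$ for some $\gamma_i\in\Gamma$. We write $t=t_i$ and $\gamma=\gamma_i$, with $i$ large.

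The manifold $Y_t\cong Y'_t$ has an algebraic class of positive square, so it is projective. The variety $\oY_t$ is K\"ahler and Moishezon with rational singularities, so it is projective too. Let $h$ be the pullback of a very general real ample class on $\oY_t$. Since $\gamma$ preserves orientations, $S$ has a framing with class $s$ whose nef class is $\gamma^{-1}h$. Let $Y_S$ be its moduli space.

Then $\gamma\colon H^2(Y_S)\to H^2(Y_t)$ is a parallel transport Hodge isometry. A small algebraic perturbation of $h$ which is positive on $\ell$ is ample on both sides. So $\gamma$ comes from an isomorphism $Y_S\cong Y_t$. This isomorphism identifies the two contractions, and hence all the loci of Lemma \ref{lem:intrinsic}. It remains to show that $K_t$ gives a strict seed.

\emph{Step 4: the support.}
Near a fiber $\PP^m$ as in (c), the family $X_t\times Y_t$ is the product of a parameter space and a neighborhood of the zero section of $T^*\PP^m$. There $K_t$ is a flat family of compactly supported sheaves deforming $\cO_{\PP^m}(-w)^{\oplus r}$. This sheaf is rigid. So near this fiber, $K_t$ is a vector bundle on $X_t\times P_t$, and it restricts to $\cO(-w)^{\oplus r}$ on the fibers.

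These fibers cover the support of $K$ outside a set of smaller dimension. By Lemma \ref{lem:limit}, every component of the support of $K_t$ meets such a neighborhood. So the support is $X_t\times P_t$. Since $K_t$ has no embedded points, it is an $\cO_{X_t\times P_t}$-module. This proves (a) and the first half of (c).

\emph{Step 5: the twist.}
We have $\Lambda_\Q=u^\perp_\Q\oplus\Q s$. By \eqref{eq:canon}, the class $q^*\theta(\bb)$ is the sum of a class restricted from $Y$ and a multiple of $c_1(\omega_P)$. Both terms are constant in the family $P_t^\sm$. So is the first Chern class of $K_{t,x}$, which is detected on a compact subset of $P^\sm\cap P^\circ$. Hence, as a sheaf on $X_t\times Y_S$, $K_t$ has slope $\gamma^{-1}\bb=\bb+\xi$ with $\xi\in\cH^\perp\subset H^2(Y_S,\Z)$.

Since $\bb$ is algebraic on $S$, the twist of $K_t$ along $Y_S$ agrees with $\xi^{0,2}$ on $P_t^\sm$. The variety $P_t$ is regular in codimension two. So $P_t^\sm$ contains a smooth projective surface on which $\omega_t\neq0$. Therefore the twist equals $\xi^{0,2}$. Tensor $K_t$ by a twisted line bundle with first Chern class $-\xi$. It becomes untwisted along $Y_S$, and it satisfies (f).

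Now $X_t$ is a compact K\"ahler manifold which is open in the algebraic space of simple sheaves on $Y_S$. So it is Moishezon, hence projective. Its Brauer class is torsion, since $K_t$ is a vector bundle on $X_t\times P_t^\sm$. Thus $K_t$ is algebraic.

\emph{Step 6: the remaining conditions.}
Suppose that $K$ is locally free on $X\times P^\circ$ at a point. Then near that point $K_t$ has $r$ generators and rank $r$ on a reduced space, so it is locally free. The bundles which occur in (c) and (e) are rigid. So (e) holds for $K_t$.

In the same way, suppose that a point satisfies the condition on lines in (c), or lies in the image in (d). Then so do all nearby points of the family. This gives the density in (d) for $k=3$. Suppose that, for infinitely many $i$, one of the remaining conditions fails on a divisor of $X_{t_i}\times P_{t_i}$ or of $X_{t_i}\times M^{(2)}_{t_i}$. The boundary of each component of $M^{(2)}$ has codimension at least two in its closure, as all strata have even dimension. So the closures of these divisors accumulate only in codimension two. This contradicts Lemma \ref{lem:limit}.
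\end{proof}

\section{Quasi-BPS categories as twisted derived categories}\label{sec:proof}

In this section, we prove Theorem \ref{intro:main} by applying Proposition \ref{prop:move} twice. The framing class needed in Section \ref{sec:Hilb} need not be algebraic on $S$. We therefore pass through an auxiliary surface, on which we change the framing.

\begin{thm}\label{thm:main}
If $S$ has Picard rank at most $19$, then there are a projective manifold $X$ of $K3^{[n]}$-type, a Brauer class $\alpha$, and a narrow sheaf $W$ such that $\Phi_W\colon D^b(X,\alpha)\to\T$ is an equivalence.
\end{thm}

\begin{proof}
\emph{Choice of classes.} The rational vectors in the period plane of $S$ are the multiples of one vector $y$, which may be zero. The orthogonal complement of $\Lambda_0+\Z y$ is even and indefinite, with at least $18$ negative directions. Its discriminant group has at most three generators. By \cite[Corollary 1.13.5]{Ni}, it contains $E_8\oplus U$, where $E_8$ is negative definite and $U$ is the hyperbolic plane.

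Choose $z\in\Lambda_0$ as in Lemma \ref{lem:lattice} (i), and put
\[
\kappa=-(w+n-1)/\langle z,v\rangle .
\]
The numerator is coprime to $d$, so it is non-zero. We may thus assume that $\kappa$ has denominator greater than $dn$. Choose a root $e\in E_8$ and put $s=e+jz$ for large $j$. Then $\Z v_0+\Z s$ is primitive, and $f=j\langle z,v_0\rangle$ is large. Put $u=v+s$ and $N=n+df-1$.

Choose $e'\in E_8$ with $\langle e,e'\rangle=w+n-N$, such that $\Z e+\Z e'$ is primitive of rank two. Since $E_8$ is unimodular, there is an isotropic $p\in E_8\oplus U$ with $\langle p,e\rangle=-1$ and $\langle p,e'\rangle=1$. For $\mathbf a=\kappa z+e'$, we have
\[
\langle p,v\rangle=0,\quad\langle p,u\rangle=-1,\quad\langle p,\mathbf a\rangle=1,\quad\langle\mathbf a,u\rangle=1-N,\quad\langle\mathbf a,v\rangle=-(w+n-1).
\]

Use the hyperbolic plane $\Z p+\Z u$ as $H^0\oplus H^4$, with $p=(0,0,1)$ and $u=(1,0,1-N)$. In these coordinates, $v$ and $s$ are as in \eqref{eq:vectors}, and $\mathbf a=(-1,b,0)$ with $b\cdot\beta=N-w$. The vectors $v_0$, $z$, and $p$ span a primitive sublattice. So the images $H$ and $\bar z$ of $v_0$ and $z$ in $p^\perp/p$ also span a primitive sublattice. Moreover, $b-\kappa\bar z$ is integral.

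\emph{The first move.} By surjectivity of the period map, there are projective K3 surfaces $S_0$ and $S_1$ with Mukai lattice $\Lambda$ and
\[
\Lambda_\alg(S_0)=\Z v_0+\Z s+\Z p,\qquad\Lambda_\alg(S_1)=\Lambda_0\oplus E_8 .
\]
We take their period planes to be very general among those containing $y$. We orient these planes so that the identifications of Mukai lattices preserve orientations, with $H$ ample on $S_0$.

Proposition \ref{prop:Hilb} gives a seed of slope $\mathbf a+v/2$ on $S_0$. Proposition \ref{prop:move} gives a strict seed of this slope on $S_1$. By Proposition \ref{prop:seed}, it comes from a narrow sheaf $W_1$ which induces an equivalence. Tensor $W_1$ by the line bundle $\theta(-e')$. This changes no weights, because $\langle e',v_0\rangle=0$. The slope becomes
\[
\bb=\kappa z+v/2\in\Lambda_0\otimes\Q .
\]

\emph{The second move.} Let $h$ be the class of the framing on $S_1$. Its projection to $\Lambda_0\otimes\R$ has positive square and is orthogonal to $v$. So there is $\zeta\in\Lambda_0\otimes\R$, orthogonal to $v$ and $h$, with $\zeta^2=-v^2$. The vector $v+\zeta$ is isotropic and orthogonal to $h$.

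By Lemma \ref{lem:lattice} (ii), there are admissible classes $s'\in\Lambda_0$ such that $\{v,s'\}^\perp$ passes arbitrarily close to $h$. We obtain a framing $(s',\sigma_0')$ of $S_1$ with $\sigma'_0$ close to the previous stability condition. Since walls are locally finite, it has the same stack $\cM$. By Proposition \ref{prop:seed}, it carries a seed of slope $\bb$.

Now $v$, $s'$, and $\bb$ are all algebraic on $S$. Proposition \ref{prop:move} gives a strict seed on $S$, and Proposition \ref{prop:seed} gives the equivalence.
\end{proof}

\begin{cor}\label{cor:def}
If $S$ has Picard rank at most $19$, then $\T$ is connected to $D^b(S^{[n]})$ by a chain of smooth and proper algebraic families of dg-categories.
\end{cor}
\begin{proof}
The class $\alpha$ is the twist defined by some $B\in H^2(X,\Q)$. After an \'etale base change, it extends over a versal algebraic family of polarized deformations of $X$. The directions of the classes $B+\xi$, for integral $\xi$, are dense in $\PP H^2(X,\R)$. So one of these classes is algebraic on a nearby fiber $X'$, and $\alpha$ is trivial there. By \cite{So}, $X'$ is connected to $S^{[n]}$ by a chain of smooth proper algebraic families.
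\end{proof}

\end{document}
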